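# Derivation of the cubic–quintic NLS equation for a condensate with a macroscopic thermal cloud. Temperature dependence of linear waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider bosons in a periodic box with repulsive two- and three-particle interactions, both in the Gross–Pitaevskii scaling. The temperature is of the order of the critical one. Starting from the many-particle Schrödinger equation, we prove that the condensate obeys a cubic–quintic nonlinear Schrödinger (NLS) equation, with a power-law error bound. The quintic coupling is half the three-particle scattering hypervolume $b$. The cubic coupling is $8\pi a+3bn_T$, where $a$ is the scattering length and $n_T$ is the thermal density. Thus the cloud produces a cubic nonlinearity even without pair forces. We obtain the dispersion of linear waves and show that for $b>8\pi a$ the sound velocity initially grows with temperature.

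## I. Introduction

A Bose–Einstein condensate with two- and three-particle forces is usually described by an NLS equation with cubic and quintic terms. Andreev [1] obtained this equation from quantum hydrodynamics, extended it to nonzero temperature, and computed the dispersion of linear waves. That derivation is formal. It expands in the interaction radius and factorizes correlation functions, and its couplings are of first order in the potentials.

At zero temperature there are rigorous results. The cubic equation was derived in the Gross–Pitaevskii (GP) scaling in [2,3]. The quintic equation was derived for softer three-particle potentials in [4–6]. The scattering hypervolume was shown to determine the ground state energy in [7], and both interactions were combined in [8]. Recently Triay and Visconti [9] derived the time-dependent quintic equation in $\mathbb R^3$ in the GP scaling, for a completely condensed gas.

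At temperatures comparable to the critical one, the equilibrium of a dilute gas with pair forces was studied in [10,11]. The closest dynamical theorem known to us is that of Caporaletti, Deuchert and Schlein [12]. It concerns mean-field pair forces and a cloud too dilute to act on the condensate. For three-particle forces, the Hartree–Fock–Popov approximation gives GP-type equations containing the thermal density [13,14], but it comes with no error estimate.

In this article we prove that the condensate obeys

$$
i\partial_t\varphi=-\Delta\varphi+8\pi a\,(|\varphi|^2+2n_T)\varphi+\frac b2\,(|\varphi|^4+6n_T|\varphi|^2+6n_T^2)\varphi . \tag{1}
$$

Both interactions are in the GP scaling and are treated to all orders. The cloud holds a finite fraction of the particles and changes the nonlinearity at leading order. To our knowledge, this is the first rigorous derivation of condensate dynamics with three-particle forces and a macroscopic thermal cloud.

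We use a form of the relative entropy method [15]. The separate treatment of high momenta follows the idea of [10], and correlation factors in time-dependent functionals were used in [3,9]. We control the cloud by a transport inequality [16] applied to the Husimi distribution.

Section II states the result and Section III collects a priori bounds. Sections IV and V treat the short-range correlations and the cloud. Section VI completes the derivation, and Section VII discusses linear waves. Three appendices contain the remaining proofs.

## II. The model and the equation for the condensate

We set $\hbar=2m=k_B=1$ and work in the bosonic Fock space over $\mathbb R^3/\mathbb Z^3$, with number operator $\mathcal N$. For a large parameter $N$, let

$$
H=-\sum_i\Delta_i+\mathcal U,\qquad \mathcal U=\sum_{i<j}W_2(x_i,x_j)+\sum_{i<j<l}W_3(x_i,x_j,x_l),
$$

$$
W_k=\ell_k^{-2}V_k(\cdot/\ell_k),\qquad \ell_2=N^{-1},\qquad \ell_3=N^{-1/2}.
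$$

The fixed potentials $V_k\ge0$ are bounded, symmetric, translation invariant and of finite range. Either may vanish.

For $k$ points we use the centre of mass $c$ and the relative coordinates $\xi=(x_i-c)_{i\le k}$. The latter lie in a subspace of dimension $d=3k-3$, and we normalize $dx_1\cdots dx_k=dc\,d\xi$. Let $f$ solve $(-\Delta_\xi+V_k)f=0$ with $f\to1$ at infinity. Then $f\in C^1$, $0<\inf f\le f\le1$, $1-f=O(|\xi|^{2-d})$ and $\nabla f=O(|\xi|^{1-d})$. Put $b_k=\int V_kf\,d\xi$. Thus $b_2=8\pi a$, and $b_3=b$ is the hypervolume of [7].

The temperature is $T=\tau N^{2/3}$ with fixed $\tau>0$. Let $h=1-\Delta$. The ideal gas state $\varrho_0=Z_0^{-1}e^{-d\Gamma(h)/T}$ has one-particle density matrix $\gamma_0=(e^{h/T}-1)^{-1}$. Poisson summation gives

$$
N^{-1}\operatorname{Tr}\gamma_0=n_T+O(N^{-1/3}),\qquad n_T=\zeta(3/2)(\tau/4\pi)^{3/2}.
$$

Let $\psi$ be a centred complex Gaussian variable with $\mathbb E|\psi|^2=n_T$, and set

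$$
P(\varphi)=\sum_{k=2,3}\frac{b_k}{k!}\,\mathbb E|\varphi+\psi|^{2k},\qquad G=\partial_{\bar\varphi}P .
$$

The function $P$ is convex, and

$$
\mathbb E|\varphi+\psi|^4=|\varphi|^4+4n_T|\varphi|^2+2n_T^2,
$$

$$
\mathbb E|\varphi+\psi|^6=|\varphi|^6+9n_T|\varphi|^4+18n_T^2|\varphi|^2+6n_T^3. \tag{2}
$$

So (1) reads $i\partial_t\varphi=-\Delta\varphi+G(\varphi)$. It conserves $\mathcal E(\varphi)=\langle\varphi,h\varphi\rangle+\int P(\varphi)$.

For a many-particle state $\varrho$, let $\gamma$ be its one-particle density matrix and let $u(x)=N^{-1/2}\operatorname{Tr}a_x\varrho$. Its excess free energy is

$$
\mathcal F(\varrho)=\frac{T\,S(\varrho|\varrho_0)+\operatorname{Tr}\mathcal U\varrho}{N}
=\frac{\operatorname{Tr}(H+\mathcal N)\varrho-TS(\varrho)+T\log Z_0}{N}.
$$

It is conserved by $\varrho_t=e^{-itH}\varrho e^{itH}$. We compare $\varrho$ with a smooth function $\varphi$ through

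$$
D(\varrho,\varphi)=\mathcal F(\varrho)-\mathcal E(\varphi)-2\operatorname{Re}\langle g,u-\varphi\rangle,\qquad g=h\varphi+G(\varphi).
$$

**Theorem.** *There is an absolute constant $\alpha>0$ with the following property. Let $\varphi_t$ be a smooth solution of (1) on $[0,t_*]$.*

*(i) If $N$ is large and $D_0:=\max\{D(\varrho,\varphi_0),0\}\le1$, then for $0\le t\le t_*$*

$$
\|u_t-\varphi_t\|_2+\frac1N\Big\|\gamma_t-N|\varphi_t\rangle\langle\varphi_t|-\gamma_0\Big\|_1\le C\,(D_0+N^{-\alpha})^{1/2}. \tag{3}
$$

*Here $\gamma_t$ belongs to $\varrho_t$, except that the symbol $\gamma_0$ always denotes the ideal gas matrix. The constant $C$ depends on $V_2,V_3,\tau,t_*$ and the solution.*

*(ii) As $N\to\infty$, $D_0\to0$ for the interacting Gibbs state*

$$
\varrho\propto\exp\Big(-\big[H+\mathcal N-\sqrt N\,(a(g_0)+a^*(g_0))\big]/T\Big). \tag{4}
$$

The hypothesis $D_0\to0$ holds whenever $u\rightharpoonup\varphi_0$ and $\mathcal F(\varrho)\to\mathcal E(\varphi_0)$. It is the thermal counterpart of the energy condition in [9], and no quasi-free structure is assumed. Part (ii) shows that every smooth $\varphi_0$ can be prepared by a symmetry-breaking source that is switched off at $t=0$. The bound on $\gamma_t$ also holds for the phase average of $\varrho$, which has the same $\gamma_t$.

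## III. Regular states and separation of scales

Fix a small $\kappa>0$, and then $\delta>0$ much smaller than $\kappa$. Put

$$
K=N^{1/3+\delta},\quad M=N^{1/10},\quad \lambda=N^{-\kappa},\quad \nu_*=N^{2\kappa},\quad R=N^{3\kappa},\quad r_k=R\ell_k,\quad r=r_3 .
$$

We write $X\lesssim Y$ for $X\le CY$. The symbols $\prec_\delta$ and $\prec_\kappa$ allow an extra factor $N^{C\delta}$ or $N^{C\kappa}$, with an absolute constant in the exponent. The exponent $\alpha>0$ may decrease from line to line.

Choose an even real $\eta\in C_c^\infty(B(0,1))$ such that $\chi(p)=\hat\eta(p/K)$ satisfies

$$
0\le\chi\le1,\qquad 1-\chi\lesssim N^{-3}\ \text{ for }|p|\le N^{1/3+\delta/2},\qquad 1-\chi\gtrsim1\ \text{ for }|p|\ge K.
$$

One can take $\hat\eta=1-(1-\hat\eta_0)^{\lceil3/\delta\rceil}$, where $\eta_0$ is a smooth probability density of small support with $\hat\eta_0\ge0$. The smoothed field is

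$$
A_x=\int K^3\eta(K(x-y))\,a_y\,dy,\qquad [A_x,A_x^*]=N\sigma,\qquad \sigma\prec_\delta1 .
$$

Angular brackets around an operator denote its expectation in $\varrho$. Define

$$
E_<=\langle d\Gamma(h1_{|p|\le M})\rangle,\qquad E_>=\langle d\Gamma(p^2(1-\chi)^2)\rangle .
$$

**Lemma 1.** *Every state satisfies $\langle\mathcal N\rangle\lesssim N(1+\mathcal F)$. If $\mathcal F\lesssim1$, then $\langle H\rangle\lesssim N^{5/3}$ and*

$$
E_<+E_>+\langle\mathcal U\rangle\le N\mathcal F+O(N^{1-\alpha}). \tag{5}
$$

*Proof.* For $0\le s(p)<1$ the Gibbs variational principle gives

$$
\langle d\Gamma(hs)\rangle\le TS(\varrho|\varrho_0)+T\sum_p\log\frac{1-e^{-h/T}}{1-e^{-h(1-s)/T}} .
$$

The contribution of each $p$ is at most $-T\log(1-s)$, and also at most $hs/(e^{h(1-s)/T}-1)$. The choices $hs=1/2$ and $s=1/2$ give the first two claims.

For (5), take $s=(1-N^{-\delta/2})\big(1_{|p|\le M}+(1-\chi)^21_{|p|>M}\big)$. The modes $|p|\le M$ contribute $O(TM^3\log N)=O(N^{29/30}\log N)$. For $M<|p|\le N^{1/3+\delta/2}$ we have $s\lesssim N^{-6}$. For larger $p$ we have $h(1-s)/T\gtrsim N^{\delta/2}$. Both of these ranges are negligible. ∎

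Let $\varrho_*=Z^{-1}e^{-(H+\mathcal N)/T}$ and $L=N^{1/3+\delta}$. We call $\varrho$ *regular* if $\mathcal F(\varrho)\lesssim1$, its range lies in $\{H+\mathcal N\le N^2\}$, and $\varrho\le e^{2L}\varrho_*$. Regular states have finite rank and remain regular in time.

Divide the torus into equal cubes $B$ of side between $N^{-1/3}/20$ and $N^{-1/3}/10$. Let $n_B$ be the number of particles in $B$. A configuration is *good* if $\sum_Bn_B^3\le CN^{1+6\delta}$, for a suitable fixed $C$.

**Lemma 2** (Appendix 1). *(a) If $\mathcal F(\varrho)\lesssim1$, there is a projection $Q$ with $q=\operatorname{Tr}Q\varrho\ge1-CN^{-\delta}$ such that $\varrho'=Q\varrho Q/q$ is regular. With $\varrho''=Q^\perp\varrho Q^\perp/(1-q)$,*

$$
q\mathcal F(\varrho')+(1-q)\mathcal F(\varrho'')\le\mathcal F(\varrho)+CN^{-1/3}. \tag{6}
$$

*(b) In a regular state the configuration is good except with probability at most $e^{-N^{1/3}}$.*

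Since $\mathcal N\le N^2$, bad configurations are negligible in all polynomial counting estimates. Let $\nu_x$ count the particles within distance $N^{-1/3}$ of $x$. On good configurations,

$$
\sup_x\nu_x\prec_\delta N^{1/3},\qquad \int\nu_x^3\,dx\prec_\delta1,\qquad \sum_i\nu_{x_i}^2\prec_\delta N. \tag{7}
$$

Until Section VI the state is regular. We regard $\Psi=\varrho^{1/2}$ as a function $\Psi(X)$ of the finite configuration $X$, with values in an auxiliary Hilbert space. We use $\int dX=\sum_n\frac1{n!}\int dx_1\cdots dx_n$, so that $(a_x\Psi)(X)=\Psi(x,X)$. A sum over the $k$-point subsets of $X$ then becomes $1/k!$ times an integral over $k$ added points.

Let $m_i$ and $m_i'$ count the other particles within distance $r$ and $r_2$ of $x_i$. These radii, and the radius in (7), may be multiplied by any fixed constant.

**Lemma 3** (Appendix 2). *We have*

$$
\Big\langle\sum m_i\Big\rangle\prec_\kappa N^{1/2},\qquad \Big\langle\sum m_i'\Big\rangle\prec_\kappa N^{-2/3},
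$$

$$
\Big\langle\sum m_i1_{m_i\ge2}\Big\rangle\prec_\kappa N^{1/3},\qquad \Big\langle\sum 1_{m_i\ge2}\Big\rangle\prec_\kappa N^{2/9},
$$

$$
\sum_i\|1_{m_i\ge1}\nabla_i\Psi\|^2\prec_\kappa N^{7/6},\qquad
\mathcal T:=\sum_i\|1_{\{m_i\ge2\text{ or }m_i'\ge1\}}\nabla_i\Psi\|^2\le E_>+O(N^{1-\alpha}).
$$

Let $\theta_c=1_{\nu_c\le\nu_*}$, and let $\iota_c$ be the indicator that no particle lies within $10r$ of $c$. Let $\operatorname{av}$ denote the average over $|\xi|\le r_k$, with $x_i=c+\xi_i$.

**Lemma 4** (Appendix 2). *For $k=2,3$,*

$$
\int dc\ \operatorname{av}\|\theta_c(a_{x_1}\cdots a_{x_k}-A_c^k)\Psi\|^2\prec_\delta N^{k-\kappa}, \tag{8}
$$

$$
\int dc\ \operatorname{av}\|(a_{x_2}\cdots a_{x_k}-A_c^{k-1})\Psi\|^2\prec_\kappa N^{k-1-1/6}. \tag{9}
$$

*For $j\le3$, and for $j\le2$ in the last bound,*

$$
\int\|A_c^j\Psi\|^2dc\prec_\delta N^j,\quad
\int\|\theta_c(1-\iota_c)A_c^j\Psi\|^2dc\prec_\kappa N^{j-1/2},\quad
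\int\|(1-\theta_c)A_c^j\Psi\|^2dc\prec_\delta N^{j-2\kappa}. \tag{10}
$$

## IV. Calculation of the short-range energy and force

Multiply $1-f(\xi/\ell_k)$ by a smooth radial cutoff that equals $1$ for $|\xi|\le r_k/2$ and $0$ for $|\xi|\ge r_k$. Call the result $1-f_k$. Put

$$
e_k=|\nabla f_k|^2+W_kf_k^2,\qquad U_k=(-\Delta_\xi+W_k)f_k .
$$

Both are supported in $|\xi|\le r_k$. The decay of $1-f$ and the identity $\ell_k^{d-2}=N^{1-k}$ give

$$
e_k\lesssim\ell_k^{-2},\quad \int e_k\,d\xi=N^{1-k}(b_k+O(R^{-1})),\quad |U_k|\lesssim N^{1-k}r_k^{-d},\quad \int U_k\,d\xi=N^{1-k}b_k. \tag{11}
$$

A *cluster* is a set of $k=2$ or $3$ particles with $|\xi|<r_k$. It is *isolated* if no other particle lies within $10r$ of its centre. Write $\Psi_k=a_{x_1}\cdots a_{x_k}\Psi$ and define

$$
\mathcal Q_k=\int dc\int_{|\xi|<r_k}d\xi\,\big(\|\iota_c\nabla_\xi\Psi_k\|^2+W_k\|\iota_c\Psi_k\|^2\big).
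$$

A particle belongs to at most one isolated cluster. Hence

$$
\mathcal Q_2/2+\mathcal Q_3/6\le\mathcal T+\langle\mathcal U\rangle\lesssim N. \tag{12}
$$

For a Fock-space valued function $Y(c,\xi)$, set

$$
L_k(Y)=\int dc\,d\xi\,\langle\iota_cY,\ \nabla f_k\cdot\nabla_\xi\Psi_k+W_kf_k\Psi_k\rangle .
$$

By Cauchy–Schwarz,

$$
|L_k(Y)|^2\le\mathcal Q_k\int dc\,d\xi\ e_k\|\iota_cY\|^2. \tag{13}
$$

Suppose that $Y=\theta_cY$ does not depend on $\xi$, and put $\|Y\|^2=\int\|Y(c)\|^2dc$. Integration by parts in $\xi$ turns the second entry in $L_k$ into $U_k\Psi_k$. Then (8) and (11) give

$$
\Big|L_k(Y)-N^{1-k}b_k\int\langle\iota_cY,A_c^k\Psi\rangle\,dc\Big|\prec_\delta N^{1-k/2-\kappa/2}\|Y\|. \tag{14}
$$

We express both the energy and the force through the bounded single-mode operators

$$
O_{jk}(x)=N^{-(j+k)/2}A_x^{*j}(1-\lambda\sigma)^{\hat n_x}A_x^k,\qquad \hat n_x=A_x^*A_x/(N\sigma).
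$$

**Proposition 1.**

$$
\mathcal F\ge\frac{E_<}N+\sum_k\frac{b_k}{k!}\int\langle O_{kk}(x)\rangle\,dx-O(N^{-\alpha}).
$$

*Proof.* Take $Y=\theta_c\iota_cA_c^k\Psi$. By (13), $\mathcal Q_k\ge2\operatorname{Re}L_k(Y)-\|Y\|^2\int e_k$. Using (14), (11) and (10), we obtain

$$
\mathcal Q_k\ge N^{1-k}b_k\int\|\theta_cA_c^k\Psi\|^2dc-O(N^{1-\alpha}).
$$

The kernel of $A_c$ is supported in the ball counted by $\nu_c$. So $\nu_c$ commutes with $\hat n_c$, and $A_c$ lowers $\nu_c$ by one. It follows that

$$
N^{-k}\|\theta_cA_c^k\Psi\|^2\ge\langle O_{kk}\rangle-\|O_{kk}\|\,\langle1_{\nu_c>\nu_*}\rangle .
$$

Since $\|O_{kk}\|\lesssim\lambda^{-3}$, (7) bounds the integral of the last term by $N^{C\delta}(\lambda\nu_*)^{-3}=N^{C\delta-3\kappa}$. Now combine (12), Lemma 3 and (5). ∎

**Proposition 2.** *For any fixed smooth function $g_t(x)$, uniformly on $[0,t_*]$,*

$$
\langle g_s,u_s\rangle\Big|_0^t=\int_0^t\Big(\langle\dot g_s,u_s\rangle+i\langle\Delta g_s,u_s\rangle-i\sum_k\frac{b_k}{(k-1)!}\int\bar g_s\langle O_{k-1,k}\rangle_s\,dx\Big)ds+O(N^{-\alpha}).
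$$

*Proof.* Let $F(x,X)$ be the minimum of $f_k$ over the clusters in $X\cup\{x\}$ that contain $x$, with $F=1$ if there are none. This function is Lipschitz. Almost everywhere, its gradient is that of a single minimizing cluster, which we call *active*. Put

$$
I(g)=\int dx\,dX\ \bar g(x)F(x,X)\,\langle\Psi(X),\Psi(x,X)\rangle .
$$

By Lemma 3,

$$
\big\langle|\{x:F<1\}|\big\rangle\lesssim r_2^3\langle\mathcal N\rangle+r^3\Big\langle\sum m_i\Big\rangle\prec_\kappa N^{-1}. \tag{15}
$$

Hence $|I(g)-\sqrt N\langle g,u\rangle|\prec_\kappa1$, and the same holds for $\dot g$.

The weak form of the Schrödinger equation gives $i\frac d{dt}I(g)=iI(\dot g)+I_1+I_2+I_3$, where

$$
I_1=\int F\,\nabla\bar g\cdot\langle\Psi(X),\nabla_x\Psi(x,X)\rangle,\qquad
I_2=-\int\bar g\,\langle\nabla_XF\cdot\nabla_X\Psi(X),\Psi(x,X)\rangle,
$$

$$
I_3=\int\bar g\,\big\langle\Psi(X),\ \nabla_{x,X}F\cdot\nabla_{x,X}\Psi(x,X)+\mathcal U_xF\,\Psi(x,X)\big\rangle .
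$$

Here $\mathcal U_x=\mathcal U(x,X)-\mathcal U(X)$. We need these terms up to $O(N^{1/2-\alpha})$.

*The term $I_1$.* By (15) and $\mathcal T\lesssim N$, replacing $F$ by $1$ costs $O(N^{C\kappa})$. What remains is $-\sqrt N\langle\Delta g,u\rangle$.

*The term $I_2$.* Apply Cauchy–Schwarz and Lemmas 1 and 3. Active triples contribute at most a constant times

$$
\Big(N\Big\langle\sum1_{m_i\ge2}\Big\rangle\Big)^{1/2}\Big(r^3\sum\|1_{m_i\ge1}\nabla_i\Psi\|^2\Big)^{1/2}\prec_\kappa N^{4/9}.
$$

Active pairs contribute at most a constant times $(N^2\langle\sum m_i'\rangle)^{1/2}(r_2^3N^{5/3})^{1/2}\prec_\kappa1$.

*The term $I_3$.* Let $\mu$ and $\mu'$ count the points of $X$ within $20r$ and $2r_2$ of $x$. Call $(x,X)$ *exceptional* if $\mu\ge3$, or if $\mu\ge2$ and $\mu'\ge1$. Otherwise $x$ belongs to at most one cluster, and that cluster is isolated. So, off the exceptional set, $I_3$ has the same integrand as

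$$
\sum_k\frac{L_k(Y_k)}{(k-1)!},\qquad Y_k=g(x_1)\,a_{x_2}\cdots a_{x_k}\Psi. \tag{16}
$$

On the exceptional set,

$$
(1+\mu)|\nabla F|^2+\mathcal U_x\lesssim N^2\mu'\mu1_{\mu\ge2}+N\mu^21_{\mu\ge3}.
$$

After integration in $x$, the mean of the right side is at most a constant times

$$
N^2r_2^3\Big\langle\sum m_i\Big\rangle+Nr^3\Big\langle\sum m_i1_{m_i\ge2}\Big\rangle\prec_\kappa N^{-1/6}.
$$

For the other factor in Cauchy–Schwarz, let $\nabla_S$ be the gradient in the variables of the active cluster. Then

$$
\int(1+\mu)^{-1}\|\nabla_S\Psi(x,X)\|^2\le\mathcal T,\qquad \int\mathcal U_x\|\Psi(x,X)\|^2\le3\langle\mathcal U\rangle .
$$

The first bound holds because all points $x$ whose active cluster contains a given particle lie within $4r$ of each other. Their weights $(1+\mu)^{-1}$ therefore sum to at most one.

The exceptional part of $I_3$ is thus $O(N^{5/12+C\kappa})$. The same estimate applies to (16), with the unique isolated cluster containing $x$ in place of the active one.

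By (13), (11), (9) and (10), we may replace $Y_k$ in (16) by $g(c)\theta_cA_c^{k-1}\Psi$. The error is $O(N^{5/12+C\kappa}+N^{1/2-\kappa+C\delta})$. Next apply (14), and remove $\theta_c\iota_c$ by (10). This gives

$$
I_3=\sum_k\frac{N^{1-k}b_k}{(k-1)!}\int\bar g(c)\langle A_c^{k-1}\Psi,A_c^k\Psi\rangle\,dc+O(N^{1/2-\alpha}).
$$

Finally, $(1-(1-\lambda\sigma)^{\hat n})^2\le\lambda A^*A/N$. Inserting $(1-\lambda\sigma)^{\hat n}$ into the scalar product therefore changes it by at most $(\lambda/N)^{1/2}\|A_c^k\Psi\|^2$. By (10), the resulting error is $O(N^{1/2-\kappa/2+C\delta})$. Integration in time proves the claim. ∎

## V. Averaging over the thermal cloud

Let $z=(z_p)$ be distributed according to the Husimi (coherent state) distribution of $\varrho$. Its finite marginals are consistent, and

$$
\mathbb Ez_p=\langle a_p\rangle,\qquad \mathbb Ez_p\bar z_{p'}=\gamma(p,p')+\delta_{pp'} .
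$$

For $\varrho_0$ the $z_p$ are independent Gaussians of variance $1+\gamma_0(p)$. By monotonicity under measurements, the relative entropy of the two distributions is at most $S(\varrho|\varrho_0)\lesssim N/T$.

Define the slow field

$$
v(x)=N^{-1/2}\sum_{|p|\le M}z_pe^{ipx},\qquad \mathbb E\langle v,hv\rangle=E_</N+O(M^5/N). \tag{17}
$$

We use Talagrand's inequality [16] in the following form. Let $z^0$ be a sequence of independent centred complex Gaussians with variances $s_p$. Any other random sequence $z$ can be coupled to it so that $\mathbb E\sum|z_p-z_p^0|^2/s_p$ is at most the relative entropy of the law of $z$ with respect to that of $z^0$.

Apply this to the modes $|p|>M$, conditionally on $v$, and use the chain rule for relative entropy. For these modes $1+\gamma_0(p)\lesssim T/M^2$. We obtain Gaussians $z_p^0$ of variance $1+\gamma_0(p)$, independent of $v$, such that

$$
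N^{-1}\,\mathbb E\sum_{|p|>M}|z_p-z_p^0|^2\lesssim M^{-2}. \tag{18}
$$

In particular $\|u-\mathbb Ev\|_2\lesssim M^{-1}$.

**Proposition 3.** *Let $o_{jk}(w)=\bar w^jw^ke^{-\lambda|w|^2}$ with $j,k\le3$, and let the Gaussian $\psi$ of Section II be independent of $v$. Then*

$$
\int\big|\langle O_{jk}(x)\rangle-\mathbb E\,o_{jk}(v(x)+\psi)\big|\,dx=O(N^{-\alpha}).
$$

*Proof.* The Wick symbol of $O_{jk}$ is $o_{jk}$. Its anti-Wick symbol $\tilde o_{jk}$ is the function whose convolution with the complex Gaussian of variance $\sigma$ equals $o_{jk}$. A Gaussian integration shows that

$$
\tilde o_{jk}(w)=\partial_\beta^j\partial_{\beta'}^k\ \frac1{1-\lambda\sigma}\exp\frac{\beta\bar w+\beta'w-\lambda|w|^2-\sigma\beta\beta'}{1-\lambda\sigma}\ \Big|_{\beta=\beta'=0}.
$$

Since $\lambda\sigma\le1/2$, this function is bounded and has Lipschitz constant $O(\lambda^{-3})$. By the definition of the Husimi distribution,

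$$
\langle O_{jk}(x)\rangle=\mathbb E\,\tilde o_{jk}\Big(N^{-1/2}\sum_p\chi(p)z_pe^{ipx}\Big).
$$

By (18) we may replace $z_p$ by $z_p^0$ for $|p|>M$, at a cost $O(\lambda^{-3}M^{-1})$ in $L^1(dx)$. For $|p|\le M$ we may replace $\chi$ by $1$. The argument of $\tilde o_{jk}$ is then $v(x)$ plus an independent Gaussian of variance

$$
N^{-1}\sum_{|p|>M}\chi^2(1+\gamma_0)=\sigma+n_T+O(N^{-7/30}).
$$

The part $\sigma$ of this variance converts $\tilde o_{jk}$ into $o_{jk}$. The remaining part gives $\psi$, with error $O(\lambda^{-3}N^{-7/30})$. ∎

## VI. Derivation of the NLS equation at nonzero temperature

We now prove part (i) of the Theorem. Part (ii) is proved in Appendix 3.

The assumption $D_0\le1$ and the bound $\|u\|_2^2\lesssim1+\mathcal F$ imply $\mathcal F\lesssim1$. Let $\varrho'$ be the regular state of Lemma 2. Since $\|Q^\perp\varrho^{1/2}\|_2^2\lesssim N^{-\delta}$, the fields $u$ of $\varrho_t$ and $\varrho'_t$ differ by $O(N^{-\delta/2})$ in $L^2$. With $D'(t)=D(\varrho'_t,\varphi_t)$, (6) gives $D'(0)\le D_0+O(N^{-\alpha})$. We work with $\varrho'_t$ until the last step.

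**Coercivity.** For $v\in\mathbb C$ define

$$
P_\lambda(v)=\sum_k\frac{b_k}{k!}\mathbb E\,o_{kk}(v+\psi),\qquad G_\lambda(v)=\sum_k\frac{b_k}{(k-1)!}\mathbb E\,o_{k-1,k}(v+\psi),
$$

$$
\mathcal B(v,\varphi)=|v-\varphi|^2+P_\lambda(v)-P(\varphi)-2\operatorname{Re}\big[\overline{G(\varphi)}(v-\varphi)\big].
$$

Propositions 1 and 3, with (17), give

$$
D'(t)\ge\mathbb E\|\nabla(v-\varphi_t)\|_2^2+\mathbb E\int\mathcal B(v,\varphi_t)\,dx-O(N^{-\alpha}). \tag{19}
$$

Let $G'$ be the real-linear derivative of $G$, and put $\mathcal R=G_\lambda(v)-G(\varphi)-G'(\varphi)(v-\varphi)$. For bounded $\varphi$ and all $v$,

$$
|v-\varphi|^2+|\mathcal R|\le C\,\mathcal B(v,\varphi)+C'\lambda. \tag{20}
$$

To see this, fix a large constant $C_1$.

- For $|v|\le C_1$ we have $P_\lambda=P+O(\lambda)$ and $G_\lambda=G+O(\lambda)$. Convexity of $P$ and Taylor's formula give (20).
- For $|v|>C_1$ we have $\mathcal B\ge\frac12|v-\varphi|^2+P_\lambda(v)$ and $|G_\lambda|\lesssim1+P_\lambda$, which again give (20).

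Hence

$$
\mathbb E\|v-\varphi_t\|_2^2+\mathbb E\|\mathcal R\|_1\le CD'(t)+O(N^{-\alpha}). \tag{21}
$$

**Time evolution.** Put $y=u-\varphi$ and $\mathcal L=h+G'(\varphi)$. The operator $\mathcal L$ is symmetric for the product $\operatorname{Re}\langle\cdot,\cdot\rangle$. By Propositions 2 and 3,

$$
i\dot y=(\mathcal L-1)y+\mathbb E\mathcal R
$$

after testing with $g_t$ and integrating in time, up to $O(N^{-\alpha})$.

From the definition of $g$, equation (1) and phase invariance, respectively,

$$
\dot g=\mathcal L\dot\varphi,\qquad ig=i\varphi-\dot\varphi,\qquad \mathcal L(i\varphi)=ig .
$$

These identities give $\dot g+(\mathcal L-1)(ig)=0$. The terms linear in $y$ therefore cancel in the evolution of $\operatorname{Re}\langle g,y\rangle$. Since $\mathcal F$ and $\mathcal E$ are conserved,

$$
D'(t)-D'(0)=-2\int_0^t\operatorname{Re}\langle ig_s,\mathbb E\mathcal R\rangle\,ds+O(N^{-\alpha}).
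$$

By (21) and Gronwall's lemma,

$$
\mathbb E\|v-\varphi_t\|_2^2\lesssim D_0+N^{-\alpha}. \tag{22}
$$

This proves the bound on $u_t$.

**The density matrix.** Let $\Pi=1_{|p|\le K}$, so that $\Pi\gamma\Pi+\Pi=\mathbb E|\Pi z\rangle\langle\Pi z|$. By (18) we may replace $\Pi z$ by $\sqrt Nv+\Pi z^0$. The error in trace norm is $O(K^{3/2}N^{1/2}/M)$. The cross terms between $v$ and $z^0$ vanish by independence.

The remaining modes satisfy

$$
\operatorname{Tr}1_{|p|\le M}(1+\gamma_0)\lesssim TM,\qquad \operatorname{Tr}(1-\Pi)\gamma\lesssim E_>/K^2,
$$

and $\operatorname{Tr}(1-\Pi)\gamma_0$ is negligible. The off-diagonal blocks of $\gamma$ are bounded by Cauchy–Schwarz. Thus

$$
\big\|\gamma-N\,\mathbb E|v\rangle\langle v|-\gamma_0\big\|_1=O(N^{1-\alpha}),
$$

and (22) gives (3) for $\varrho'_t$.

**Return to $\varrho$.** By (21), $D'(0)\ge-O(N^{-\alpha})$. So (6) implies $(1-q)\mathcal F(\varrho'')\le D_0+O(N^{-\alpha})$. By Lemma 1,

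$$
\|\mathcal N^{1/2}Q^\perp\varrho^{1/2}\|_2^2\lesssim N(D_0+N^{-\alpha}).
$$

The evolution conserves this norm. By Cauchy–Schwarz, the density matrices of $\varrho_t$ and $\varrho_t'$ differ by at most $CN(D_0+N^{-\alpha})^{1/2}$ in trace norm. This proves (3). ∎

## VII. Linear wave dispersion at nonzero temperature

Normalize the mean particle number to $N$, so that the condensate density is $n_0=1-n_T>0$. Then $n_T=(T/T_c)^{3/2}$, with $T_c$ the ideal gas critical temperature.

Take $\varphi_0=\sqrt{n_0}\,(1+\epsilon\cos p\cdot x)$ with $0\ne p\in2\pi\mathbb Z^3$. On any fixed time interval and for small $\epsilon$, the solution of (1) is smooth and depends smoothly on $\epsilon$. Remove the phase of the uniform solution and write $\varphi=\sqrt{n_0}(1+y_1+iy_2)$. To first order,

$$
\dot y_1=-\Delta y_2,\qquad \dot y_2=\Delta y_1-2n_0\big[8\pi a+b(n_0+3n_T)\big]y_1 .
$$

Trace norm convergence implies $L^1$ convergence of densities, and $\gamma_0$ has constant density. The Theorem therefore gives the response of the many-particle system.

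**Corollary.** *For the initial states (4), in $L^1(dx)$,*

$$
\lim_{\epsilon\to0}\lim_{N\to\infty}\frac{N^{-1}\gamma_t(x,x)-1}{\epsilon}=2n_0\cos(p\cdot x)\cos\omega t,
$$

$$
\omega^2=p^4+c_s^2p^2,\qquad c_s^2=2(1-n_T)\,(8\pi a+b+2bn_T). \tag{23}
$$

For $b=0$ the velocity $c_s$ decreases on heating. For $b>8\pi a$ it increases until $n_T=(b-8\pi a)/(4b)$. With three-particle forces alone, $c_s^2$ reaches $9/8$ of its low-temperature limit at $n_T=1/4$.

Two differences from [1] should be noted. First, the term linear in the thermal density in the three-particle correlation (2) has coefficient $9$, whereas the stress tensor of [1] has $5$. Second, only one branch appears in the density response. The cloud stays uniform to leading order in this regime, so the two-fluid equations of [1] do not describe it.

## VIII. Conclusion

We derived the cubic–quintic equation (1) from the many-particle dynamics, in the presence of a macroscopic thermal cloud and with both interactions in the GP scaling. The couplings depend only on $a$, $b$ and $n_T$. The cloud adds $3bn_T$ to the cubic coupling, and this can make the sound velocity grow with temperature.

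The result is restricted to a periodic box, bounded repulsive potentials, and initial states with a definite phase or their phase averages. The exponent $\alpha$ is small and has not been optimized. We do not recover the sharper zero-temperature rate of [9].

## Appendix 1. Regular states

*Proof of Lemma 2(a).* We use spectral pinching, as in [17]. We have

$$
S(\varrho|\varrho_*)=N\mathcal F/T+\log(Z/Z_0)\ge0,\qquad Z\le Z_0 .
$$

Hence both $S(\varrho|\varrho_*)$ and $\log(Z_0/Z)$ are $O(N^{1/3})$.

Let $\Pi_j=1_{j\le H+\mathcal N<j+1}$ and $\tilde\varrho=\tilde Z^{-1}\sum_je^{-j/T}\Pi_j$. This state commutes with $\varrho_*$ and agrees with it up to factors $e^{\pm1/T}$. Let $Q'$ be the sum over $j$ of the spectral projections of $\Pi_j\varrho\Pi_j$ onto eigenvalues above $e^{L-j/T}/\tilde Z$. Then $\operatorname{Tr}Q'\tilde\varrho\le e^{-L}$. Monotonicity of relative entropy gives

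$$
L\operatorname{Tr}Q'\varrho\le S(\varrho|\tilde\varrho)+\log2\lesssim N^{1/3}.
$$

Set $Q=(1-Q')\sum_{j+1\le N^2}\Pi_j$. Lemma 1 and Markov's inequality give $1-q\lesssim N^{-\delta}$. By Cauchy–Schwarz,

$$
Q\varrho Q\le N^2\sum_jQ\Pi_j\varrho\Pi_jQ\le N^2e^L\tilde\varrho .
$$

The projection $Q$ commutes with $\sum_jj\Pi_j$, which differs from $H+\mathcal N$ by at most $1$. Pinching increases entropy, so $qS(\varrho')+(1-q)S(\varrho'')\ge S(\varrho)-\log2$. These two facts give (6). Together with the preceding display, they show that $\varrho'$ is regular.

*Proof of Lemma 2(b).* Since $\mathcal U\ge0$, the Feynman–Kac formula bounds the position density of $\varrho_*$ by $Z_0/Z$ times that of $\varrho_0$. So the probability of any set of configurations in a regular state is at most $e^{3L}$ times its probability in $\varrho_0$.

The state $\varrho_0$ is a mixture of coherent states $\sqrt N\psi(x)$, where $\psi$ is a Gaussian field with covariance $\gamma_0/N\le(T/N)h^{-1}$. We have $\mathbb E\|\psi\|_6^6\lesssim1$. Gaussian concentration and the Sobolev inequality show that $\|\psi\|_6\le N^\delta$, except with probability $\exp(-N^{1/3+2\delta}/C)$.

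Given such a $\psi$, the $n_B$ are independent Poisson variables with means $\bar n_B=N\int_B|\psi|^2$. By Hölder's inequality, $\sum\bar n_B^3\lesssim N^{1+6\delta}$. The variables $y_B=(n_B-2\bar n_B-\log N)_+$ satisfy $\mathbb Ee^{y_B}\le1+1/N$. Thus $\sum y_B\le N^{1/3+2\delta}$, except with probability $C\exp(-N^{1/3+2\delta})$.

The triangle inequality in $\ell^3$ now shows that the configuration is good. Both exceptional probabilities remain below $\frac12e^{-N^{1/3}}$ after multiplication by $e^{3L}$. ∎

## Appendix 2. Counting and smoothing estimates

Split $a_y=A_y+(a_y-A_y)$. Let $\Omega(y,X)\ge0$ be a weight bounded by a power of $N$. By Cauchy–Schwarz,

$$
\int dy\,dX\ \Omega\,\|A_y\Psi(X)\|^2\lesssim K^3\Big\langle\sum_i\int_{|y-x_i|\le1/K}\Omega(y,X\setminus x_i)\,dy\Big\rangle. \tag{24}
$$

The same holds for $\nabla_yA_y$, with an extra factor $K^2$. For the other part,

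$$
\int dy\,dX\ \Omega\,\|(a_y-A_y)\Psi(X)\|^2\lesssim N\sup_{B,\ X\text{ good}}\|\Omega(\cdot,X)\|_{L^{3/2}(B)}+N^{-10}. \tag{25}
$$

To prove (25) for good $X$, apply Hölder's inequality and

$$
\|\phi\|_{L^6(B)}^2\lesssim\|\nabla\phi\|_{L^2(B)}^2+N^{2/3}\|\phi\|_{L^2(B)}^2
$$

in each cube. Summing gives the factor $E_>+N^{2/3}\langle d\Gamma((1-\chi)^2)\rangle\lesssim N$. For bad $X$, use that $1-\chi$ is a contraction in the variable $y$ and that adding a particle keeps a configuration bad.

*Proof of Lemma 3.* Let $m,m',\nu$ be the counts around $y$. We obtain the following bounds, up to factors $N^{C\kappa}$.

| Weight $\Omega$ | Bound in (24) | Bound in (25) |
|---|---|---|
| $m$ | $N^{1/2}$ | $N^{1/3}$ |
| $m\nu$ | $N^{1/2}$ | $N^{2/3}$ |
| $m'$ | $N^{-1}$ | $N^{-2/3}$ |
| $m1_{m\ge2}$ | $N^{1/6}$ | $N^{1/3}$ |
| $1_{m\ge2}$ | $N^{1/6}$ | $N^{2/9}$ |

For the last column, (7) gives

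$$
\|m\|_{L^{3/2}(B)}\prec_\delta N^{1/3}r^2,\qquad \|m'\|_{L^{3/2}(B)}\prec_\delta N^{1/3}r_2^2,\qquad \|1_{m\ge2}\|_{L^{3/2}(B)}\prec_\delta(N^{1/3}r^3)^{2/3}.
$$

In the middle column, the first two entries are at most $CK^3r^3\langle\sum\nu_{x_i}^2\rangle$, and the third is the same with $r_2$. In the last two rows, every particle counted by $m$ has a neighbour within $2r$. These entries are therefore at most $CK^3r^3\langle\sum m_i\nu_{x_i}\rangle$, and $\langle\sum m_i\nu_{x_i}\rangle\prec_\kappa N^{2/3}$ by the second row.

Adding the two columns proves the four counting bounds. In the kinetic bounds, the part containing $1-\chi$ has squared norm at most $E_>$. By (24), the smoothed parts are $\prec_\kappa K^2N^{1/2}$ and $\prec_\kappa K^2N^{1/6}$, respectively. The triangle inequality finishes the proof. ∎

*Proof of Lemma 4.* Apply Cauchy–Schwarz to each $A_c$. The three integrands in (10) are then bounded by $CK^{3j}$ times the means of

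$$
\nu_c^j,\qquad (\nu_*+3)^j(1-\iota_c),\qquad \nu_c^j1_{\nu_c>\nu_*},
$$

respectively. Now (10) follows from (7) and $\int(1-\iota_c)\,dc\lesssim r^3\mathcal N$.

For (8) and (9), let $j=k$ or $j=k-1$ be the number of fields. First replace the $a_{x_i}$ by $A_{x_i}$ one at a time. Each difference contains one factor $a_y-A_y$. After averaging over $\xi$, its squared norm is bounded by the left side of (25), with a weight built as follows:

- each other smoothed field gives $CK^3$ times the number of particles within $2/K$ of $y$;
- each unsmoothed field gives $Cr_k^{-3}$ times the number of particles within $2r_k$ of $y$.

Suppose that at most $n$ particles lie within $2/K$ of the cube $B$. Since $K\le r_k^{-1}$ and $K^3N^{-2/3}\le r_k^{-1}$, this weight satisfies

$$
\|\Omega\|_{L^{3/2}(B)}\lesssim n^{j-1}r_k^{5-3j}\qquad(j=2,3).
$$

In (8), the factor $\theta_c$ lets us take $n=\nu_*+2$ wherever the weight is nonzero. So (25) gives $N^k\nu_*^{k-1}R^{5-3k}\le N^{k-\kappa}$. In (9) with $k=3$, we take $n\prec_\delta N^{1/3}$ and obtain $N^{11/6}$. In (9) with $k=2$, the weight is constant and we obtain $N^{1/3}$.

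It remains to replace each $A_{x_i}$ by $A_c$. The kernel of the difference is supported within $2/K$ of $c$ and has $L^2$ norm $O(Kr\,K^{3/2})$. As in the first bound of (10), the total squared error is $\prec_\delta(Kr)^2N^j\prec_\kappa N^{j-1/3}$. ∎

## Appendix 3. Gibbs initial states

The state (4) minimizes $D(\cdot,\varphi_0)$ by the Gibbs variational principle. It therefore suffices to find trial states with $\limsup D\le O(1/R)$. In this appendix $R$ is a large constant independent of $N$, and $\varphi=\varphi_0$.

Let

$$
H_1=\int(a_x-\sqrt N\varphi)^*\,h\,(a_x-\sqrt N\varphi)\,dx,\qquad \varrho_1=Z_0^{-1}e^{-H_1/T}.
$$

Let $J(X)$ be the product of $f_k$ over all clusters in $X$. We take $\varrho=J\varrho_1J/q$ with $q=\operatorname{Tr}J^2\varrho_1$. Jastrow factors on thermal states were used in [11]; see also [18].

Since $0\le J\le1$, the operator Jensen inequality [19] gives $(J\varrho_1J)\log(J\varrho_1J)\le J(\varrho_1\log\varrho_1)J$. Taking the trace, we obtain

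$$
N\big(\mathcal F(\varrho)-2\operatorname{Re}\langle h\varphi,u\rangle+\langle\varphi,h\varphi\rangle\big)
\le q^{-1}\operatorname{Tr}\varrho_1\big(\mathcal UJ^2-\tfrac12[J,[J,H_1]]\big)-T\log q. \tag{26}
$$

The state $\varrho_1$ is a mixture of coherent states $\sqrt N(\varphi+\psi)$, with the Gaussian field $\psi$ of Appendix 1. Given $\psi$, the configuration is a Poisson process of intensity $N|\varphi+\psi|^2$. Its averaged $j$-point functions are $O(N^j)$, so the mean number of clusters is $O_R(1)$. Since $\inf f_k>0$, Jensen's inequality gives $q\ge1/C_R$. Thus $T\log q=o(N)$.

An added point $x$ forms a cluster with probability $O_R(1/N)$, also when weighted by $|\varphi+\psi|(x)$. This has two consequences. First, the terms of $H_1$ linear in $a,a^*$ contribute $O_R(1)$ to (26). Second,

$$
q\,u(x)=\mathbb E\big[(\varphi+\psi)(x)J(X)J(x,X)\big]=q\varphi(x)+\mathbb E[\psi(x)J^2]+O_R(1/N).
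$$

For fixed $\phi\in L^2$ we have $\mathbb E|\langle\phi,\psi\rangle|^2\lesssim T/N$. Hence $u\rightharpoonup\varphi$.

The rest of the trace in (26) is the mean of

$$
|\nabla J|^2+\mathcal UJ^2\le\sum_Se_{|S|}(S)\,J(X\setminus S)^2+\sum_{S\ne S',\ S\cap S'\ne\emptyset}|\nabla f_{|S|}(S)|\,|\nabla f_{|S'|}(S')|,
$$

where $S,S'$ run over clusters. The second sum has mean $O_R(N^{1/2})$. Its largest part comes from two triples sharing two points and is of order $N\cdot N^4r^9$.

By the Poisson property, the mean of the first sum equals

$$
N\sum_k\frac1{k!}\,\mathbb E\big[\Theta_k\,\mathbb E(J^2\mid\psi)\big],\qquad
\Theta_k=N^{k-1}\int e_k\prod_{i=1}^k|\varphi+\psi|^2(x_i)\,dx_1\cdots dx_k .
$$

The covariance $\mathcal C(x-y)$ of $\psi$ is bounded. It tends to $n_T$ uniformly for $|x-y|\le2r$, because $Tr^2\to0$. Moreover, $\int|\mathcal C|^2=N^{-2}\sum_p\gamma_0(p)^2\to0$.

By Wick's theorem and (11), the mean of $\Theta_k$ therefore tends to $(b_k+O(1/R))\int\mathbb E|\varphi+\psi|^{2k}$, with $\psi$ now the Gaussian variable of Section II. The variance of $\Theta_k$ tends to zero, because each of its terms contains a covariance linking the two clusters.

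The factor $\mathbb E(J^2\mid\psi)$ is at most $1$ and has mean $q\ge1/C_R$. So the right side of (26) is at most $N\big(\int P(\varphi)+O(1/R)+o(1)\big)$. Together with $u\rightharpoonup\varphi$, this gives $\limsup D\le O(1/R)$. Letting $R\to\infty$ proves part (ii). ∎
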